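# The efficiency bound for semiparametric estimation of the memory parameter, and an estimator that attains it for every $d$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Robinson (1995) conjectured that the local Whittle variance $1/4$ is the semiparametric efficiency bound for the memory parameter $d$. We prove that for linear processes with i.i.d. innovations the bound is $1/(4\mathcal I)$, where $\mathcal I\ge1$ is the Fisher information of the standardized innovations. So $1/4$ is the bound for Gaussian innovations and for no others. One explicit estimator attains the bound for every real $d$, without knowledge of the innovation law, the short-run dynamics or the trend. We also find the exact asymptotic length of the shortest honest equal-tailed interval for $d$ over the usual local smoothness classes. Finally, we remove the restriction of the exact local Whittle estimator to search intervals of width $9/2$.

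## 1. Introduction

Phillips and Shimotsu (2004) showed that the local Whittle (LW) estimator has a nonnormal limit for $3/4\le d\le1$, and that it converges to $1$ when $d>1$ or a polynomial trend is present. They closed by asking what a good general-purpose estimator of $d$ would be. A full answer needs an estimator that is valid for all $d$, together with a proof that it cannot be improved.

**Best previous results.** Let $n$ be the sample size and $m$ the number of Fourier frequencies used.

* *Range of validity.* Robinson (1995) proved $\sqrt m(\hat d_{LW}-d)\Rightarrow\mathcal N(0,1/4)$ for $|d|<1/2$. Tapering extends the range but raises the variance (Velasco 1999; Hurvich and Chen 2000). Abadir, Distaso and Giraitis (2007) keep variance $1/4$ for $d>-3/2$, half-integers excepted.
* *Exact local Whittle (ELW).* The ELW estimator of Shimotsu and Phillips (2005) has variance $1/4$ for all $d$. It requires a known mean and a search interval of width at most $9/2$, a restriction they report being unable to remove. Shimotsu (2010) allows polynomial trends when $-1/2<d<7/4$.
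* *Optimality.* Minimax and adaptive rates are known for local smoothness classes (Giraitis, Robinson and Samarov 1997, 2000; Andrews and Sun 2004), but these results do not give the constants. Iouditsky, Moulines and Soulier (2001) treat the different problem of globally smooth spectra. Gains from non-Gaussianity are known when the autocorrelation is parametric (Hallin et al. 1999; Robinson 2005).
* *The conjecture.* The survey of Blevins (2026, footnote 1) records the conjecture of Robinson (1995, p. 1640) as open: the bound has not been established, and no estimator has achieved a variance below $1/4$.

**What is new.** Theorem 1 gives an estimator with the asymptotic bias of LW and variance $1/(4\mathcal I)$, for every $d$ and under unknown trends.

To prove optimality, the conjecture must first be made precise, because any estimator can lower its variance by using a wider band. We do this in two ways. Theorem 2 fixes the band on which the LW working model is correct. Theorem 3 uses a criterion that involves no bandwidth. In both cases the lower bound covers all estimators and is attained exactly.

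Theorem 4 removes the $9/2$ restriction.

## 2. Results

We observe
$$X_t=\mu(t)+\Delta_+^{-d}u_t\quad(1\le t\le n),\qquad \Delta_+^{-d}u_t=\sum_{k=0}^{t-1}\frac{(d)_k}{k!}u_{t-k},\qquad u_t=\sum_{k\ge0}c_k\varepsilon_{t-k}.$$
The $\varepsilon_t$ are i.i.d. with a fixed law of mean $0$, variance $1$ and finite fourth moment. If this law has an absolutely continuous density $f$, put $\psi=-f'/f$ and $\mathcal I=E\psi(\varepsilon_0)^2$. Otherwise put $\mathcal I=\infty$. Always $\mathcal I\ge1$, with equality only for the normal law. The Laplace law has $\mathcal I=2$.

Write $C(z)=\sum c_kz^k$ and $F(\lambda)=|C(e^{i\lambda})|^2$. For a power series $A$, put $|A|_\nu=\sum_k(1+k)^\nu|A_k|$. This norm is submultiplicative.

Fix $\beta\in(0,2]$, $\nu\in(\beta/2,\beta)$, $M>1$ and positive constants $M_0,M_1,\dots$. Let $\Theta$ be the set of $(d,C,\mu)$ with
$$|d|\le M,\qquad |C|_\nu\le M,\qquad |1/C|_\nu\le M,\qquad |\mu^{(k)}(t)|\le M_kt^{M-k}\quad(t\ge1,\ k\ge0).$$
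Our estimator does not use $\nu$, $M$ or the $M_k$. It therefore covers every real $d$, every causal invertible ARMA filter, and every finite sum of trends $t^\alpha$ with unknown real exponents.

The bandwidth $m$ need not be an integer. Put $\omega=2\pi m/n$. For $L>0$ and $\lambda_0\in(0,\pi]$, define two subsets of $\Theta$:
$$\Theta(L)=\{|F(\lambda)/F(0)-1|\le L\lambda^\beta\text{ on }[0,\lambda_0]\},\qquad \Theta^\flat_m=\{F\text{ is constant on }[0,\omega]\}.$$
The first is the standard local smoothness class. The second is the class on which the LW working model is exact.

Let $\mathcal K$ consist of the functions $b\log x\,1_{(0,1)}(x)+K_0(x)$ on $(0,\infty)$, where $b\in\mathbb R$ and $K_0$ has bounded variation and bounded support. A *kernel* is a $K\in\mathcal K$ with
$$\int K=0,\qquad -2\int K(x)\log x\,dx=1 .$$
The LW kernel is $K_{LW}=-\frac12(1+\log x)1_{(0,1]}$. It has $\|K_{LW}\|^2=\int K_{LW}^2=1/4$.

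Section 3 defines statistics $\hat d$ and $\hat v$ that depend only on the data, $K$ and $m$.

**Theorem 1 (the estimator).** Let $K$ be a kernel, and let $n^c\le m=O(n^{2\beta/(2\beta+1)})$ for some $c>0$. Uniformly over $\Theta(L)$,
$$\sqrt m\,(\hat d-d-b_n)\Rightarrow\mathcal N\big(0,\|K\|^2/\mathcal I\big),\qquad \hat v\to_p1/\mathcal I,$$
where
$$b_n=\int K(x)\Big(\frac{F(\omega x)}{F(0)}-1\Big)dx .$$
If $K$ vanishes outside $(0,1]$, the same holds uniformly over $\Theta_m^\flat$.

For $K=K_{LW}$, $b_n$ is the usual first-order LW bias. If also $m=o(n^{2\beta/(2\beta+1)})$, then
$$\sqrt m(\hat d-d)\Rightarrow\mathcal N\Big(0,\frac1{4\mathcal I}\Big)\qquad\text{for every real }d.$$

**Theorem 2 (the efficiency bound).** Let $\mathcal I<\infty$ and $m\asymp n^{2\beta/(2\beta+1)}$. For every bounded continuous nondecreasing $\mathcal L:[0,\infty)\to[0,\infty)$,
$$\lim_{n\to\infty}\ \inf_{T_n}\ \sup_{\Theta^\flat_m}E\,\mathcal L\big(\sqrt m\,|T_n-d|\big)=E\,\mathcal L\Big(\big|\mathcal N\big(0,\tfrac1{4\mathcal I}\big)\big|\Big).$$
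The infimum is over all estimators, including those that know the innovation law. The limit is attained by $\hat d$ with $K=K_{LW}$.

As $\beta$ varies, this covers every bandwidth $m\asymp n^a$ with $0<a\le4/5$.

Next fix $\alpha\in(0,1/2)$, and let $z_\alpha$ be the upper $\alpha$-quantile of $\mathcal N(0,1)$. Let $r_n^*$ be the infimum of those $r$ for which some estimator $T_n$ satisfies
$$\Pr(T_n>d+r)\le\alpha\quad\text{and}\quad\Pr(T_n<d-r)\le\alpha\qquad\text{throughout }\Theta(L).$$
Define
$$J_\beta=\min_{b\in\mathbb R}\int_0^\infty\big(|b-2\log x|-x^\beta\big)_+^2\,dx .$$

**Theorem 3 (the exact minimax constant).** If $\mathcal I<\infty$, then $r_n^*/r_n\to1$, where
$$r_n=L^{1/(2\beta+1)}\Big(\frac{2\pi z_\alpha^2}{n\,\mathcal I\,J_\beta}\Big)^{\beta/(2\beta+1)} .$$
Moreover, there are statistics $\hat d^*$ and $\hat r$, depending only on the data and $(\alpha,\beta,L)$, such that $\hat r/r_n\to_p1$ uniformly over $\Theta(L)$ and
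$$\limsup_n\ \sup_{\Theta(L)}\Pr\big(\pm(\hat d^*-d)>\hat r\big)\le\alpha .$$

Numerically, $J_2\approx3.64$. For $\beta=2$, an estimator with the LW bias and variance, at its best bandwidth, needs about $1.09\,\mathcal I$ times as many observations to reach the same length.

If $\mathcal I=\infty$, as for uniform or discrete innovations, apply Theorem 1 with $m=\epsilon n^{2\beta/(2\beta+1)}$ and let $\epsilon\to0$. This gives $r_n^*=o(n^{-\beta/(2\beta+1)})$, so even the Gaussian minimax rate is beaten.

**Theorem 4 (ELW on any interval).** In Theorems 2.1 and 2.2 of Shimotsu and Phillips (2005), the assumption $\Delta_2-\Delta_1\le9/2$ can be deleted. That is, under their remaining assumptions, the ELW estimator on any compact interval $[\Delta_1,\Delta_2]\ni d$ is consistent, and it is asymptotically $\mathcal N(0,1/4)$ if $d$ is an interior point.

**Scope.** Theorems 1–3 use independence of the innovations, and are not claimed for martingale difference innovations. The tuning sequences below are chosen for the proofs. We make no finite-sample claims.

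## 3. The estimator

High-order differences of $X$ have almost no low-frequency content. Nonlinear functions of these differences do have low-frequency content. Unless the innovations are Gaussian, that content is correlated with the low-frequency noise that limits LW. We use such functions as control variates.

Related ideas are covariate and residual augmentation in unit root testing (Hansen 1995; Im, Lee and Tieslau 2014) and series estimation of the score (Beran 1976; Robinson 2005).

Let $\ell=\log n$. Fix a smooth $\Phi:\mathbb R\to[0,1]$ that equals $0$ on $(-\infty,1]$ and $1$ on $[2,\infty)$. Put
$$h_t=\Phi(\ell t/n)\,\Phi(\ell(1-t/n)),\qquad H=\sum_th_t^2\sim n,\qquad W_Y(x)=H^{-1/2}\sum_th_tY_te^{it\omega x}.$$

**Pilot.** Set
$$\tilde d=\frac12-\frac12\log_2\frac{\int_{1/2}^1|W_X|^2}{\int_{1/4}^{1/2}|W_X|^2},\qquad V(x)=(1-e^{i\omega x})^{\tilde d}\,W_X(x).$$

**Control variates.** Let $N=\lceil\sqrt\ell\,\rceil$ and $D=\lceil(\log N)^{1/3}\rceil$. Let $\mathcal A$ be the set of polynomials of degree at most $N$ with coefficients in $N^{-2}\mathbb Z\cap[-N,N]$. Let $Z_t$ be the vector with entries
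$$\cos\Big(\sum_kA_k\Delta^DX_{t-k}\Big),\qquad \sin\Big(\sum_kA_k\Delta^DX_{t-k}\Big)\qquad(A\in\mathcal A).$$
Its dimension is $n^{o(1)}$, and for large $n$ it is observed wherever $h_t\neq0$. Put
$$\hat G=2\int_{1/2}^1|V|^2,\qquad \hat\Sigma=2\,\mathrm{Re}\int_{1/2}^1V\,\overline{W_Z},\qquad \hat\Omega=2\,\mathrm{Re}\int_{1/2}^1W_Z\overline{W_Z}^{\top},$$
$$\hat\gamma=(\hat\Omega+\ell^{-1}I)^{-1}\hat\Sigma,\qquad \hat v=1-\hat\gamma^\top\hat\Sigma/\hat G .$$

**Correction.** Define
$$\kappa(y)=\int K(x)\cos(xy)\,dx,\qquad \kappa_k=\kappa(k\omega),\qquad \tilde\kappa_k=\kappa_k\,\Phi(\ell k\omega)\{1-\Phi(k\omega/\ell)\},$$
and $\tilde K(x)=\frac{2\omega}{\pi}\sum_{k\ge1}\tilde\kappa_ke^{ik\omega x}$. With $\mathcal X=[m^{-3/4},\pi/\omega]$, the estimator is
$$\hat d=\tilde d+\frac1{\hat G}\int_{\mathcal X}\Big\{K|V|^2-\mathrm{Re}\big(\tilde K\,V\,\hat\gamma^\top\overline{W_Z}\big)\Big\}dx .$$
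Undefined expressions are set to $0$.

## 4. Lemmas

In Sections 4 and 5 the parameter may vary with $n$, and $m$ is as in Theorem 1. Thus $\omega\le n^{-c}$ and $\omega^\beta=O(m^{-1/2})$. The letter $c$ denotes positive constants that may change from line to line.

We write $a\lesssim b$ for $a=O(b)$, and $a\preceq b$ for $a\le n^{o(1)}b$. A quantity is *negligible* if it is $O(n^{-k})$ for every $k$. All bounds are uniform in the parameter and in $A\in\mathcal A$. Since $|\mathcal A|\preceq1$, coordinatewise moment bounds of type $\preceq$ extend to vectors and matrices.

The cosine transform of any member of $\mathcal K$ is $O((1+|y|)^{-1})$ and has bounded derivatives of all orders. For the logarithmic part, this follows from $\int_0^1\log x\cos(xy)\,dx=-\mathrm{Si}(y)/y$.

Hence the $j$th differences of $\tilde\kappa_k$ are $O((\ell\omega)^j)$. Also $\tilde\kappa_k=0$ unless $1/\ell\le k\omega\le2\ell$. Using $\kappa_0=0$, Parseval's identity and summation by parts, we get
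$$\sum_{k\ge1}\kappa_k^2=\frac{\pi\|K\|^2}{2\omega},\qquad \sum_{k\ge1}(\kappa_k-\tilde\kappa_k)^2\lesssim\frac1{\ell\omega},\qquad |\tilde K(x)|\preceq(1+x)^{-3}\ \text{ on }[0,\pi/\omega].\tag{1}$$

### 4.1 Tapered transforms for all $d$

**Lemma 1.** Uniformly in $x\in\mathcal X$, $W_\mu(x)$ is negligible and
$$\Big\|\sup_{|\theta|\le M}\big|(1-e^{i\omega x})^{-\theta}W_{\Delta_+^\theta u}(x)-W_u(x)\big|\Big\|_2\preceq\frac1{mx}.$$

*Proof.* Put $\lambda=\omega x$, so that $n\lambda=2\pi mx\ge m^{1/4}$. Summing by parts $k$ times gives $|\sum h_t\mu(t)e^{it\lambda}|\lesssim n^{M+1}(\ell/(n\lambda))^k$. This proves the first claim.

Let $r=e^{-1/n}$, $\hat g(y)=\sum_th_te^{t/n}e^{ity}$ and $\mathcal U(z)=\sum_{t\ge1}u_tz^t$. The generating function of $\Delta_+^\theta u$ is $(1-z)^\theta\mathcal U(z)$. So the difference in the lemma equals
$$\frac1{2\pi\sqrt H}\int_{-\pi}^{\pi}\hat g(y)\,\{q(y)^\theta-1\}\,\mathcal U(re^{i(\lambda-y)})\,dy,\qquad q(y)=\frac{1-re^{i(\lambda-y)}}{1-e^{i\lambda}}.\tag{2}$$

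We have $|q-1|\lesssim(1+n|y|)/(n\lambda)$. If $|q-1|\le1/2$, then $|q^\theta-1|\lesssim|q-1|$. Otherwise $n\lambda\lesssim1+n|y|$, and both $|q|$ and $1/|q|\le\lambda/(1-r)$ are $O(1+n|y|)$. In either case,
$$\sup_{|\theta|\le M}|q(y)^\theta-1|\lesssim(1+n|y|)^{M+1}/(n\lambda).\tag{3}$$

Summation by parts gives $|\hat g(y)|\lesssim n(1+n|y|/\ell)^{-k}$ for each $k$. Since $F$ is bounded, $\|\mathcal U(re^{iy})\|_2\lesssim\sqrt n$. Minkowski's inequality in (2) finishes the proof. ∎

### 4.2 Bilinear forms

We use the dependence measure of Wu (2005), and a martingale approximation in the spirit of Liu and Wu (2010).

Let $\mathcal F_t=\sigma(\varepsilon_s:s\le t)$ and $\mathcal P_t=E(\cdot|\mathcal F_t)-E(\cdot|\mathcal F_{t-1})$. Consider centered sequences of the form $\xi_t=g(\varepsilon_t,\varepsilon_{t-1},\dots)$. A superscript $(r)$ means that $\varepsilon_r$ is replaced by an independent copy. Put
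$$\delta_j(\xi)=\|\xi_j-\xi_j^{(0)}\|_4,\qquad\langle\xi\rangle=\sum_{j\ge0}\delta_j(\xi).$$
We have $\xi_t=\sum_j\mathcal P_{t-j}\xi_t$ and $\|\mathcal P_{t-j}\xi_t\|_4\le\delta_j(\xi)$. Burkholder's inequality therefore gives
$$\Big\|\sum_ta_t\xi_t\Big\|_4\lesssim\langle\xi\rangle\|a\|,\tag{4}$$
where $\|a\|$ is the Euclidean norm of a sequence or array.

**Lemma 2.** For a finitely supported array $a$, the standard deviation of $S=\sum_{s,t}a_{st}\xi_s\zeta_t$ is $O(\langle\xi\rangle\langle\zeta\rangle\|a\|)$.

*Proof.* Write
$$S-S^{(r)}=\sum_s(\xi_s-\xi_s^{(r)})\sum_ta_{st}\zeta_t+\sum_t(\zeta_t-\zeta_t^{(r)})\sum_sa_{st}\xi_s^{(r)}.$$
By Hölder's inequality and (4),
$$\|S-S^{(r)}\|_2\lesssim\langle\zeta\rangle\sum_s\delta_{s-r}(\xi)\|a_{s\cdot}\|+\langle\xi\rangle\sum_t\delta_{t-r}(\zeta)\|a_{\cdot t}\|.$$
Now apply the Efron–Stein inequality $\mathrm{Var}\,S\le\frac12\sum_r\|S-S^{(r)}\|_2^2$ and Young's convolution inequality. ∎

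Put $\xi_t^{[k]}=\mathcal P_t\xi_{t+k}$, so that $\xi_t=\sum_{k\ge0}\xi^{[k]}_{t-k}$. Define the martingale differences $\xi_t^\circ=\sum_{k\ge0}\xi_t^{[k]}$. Call $\xi$ *regular* if $\sum_k(1+k)^\nu\langle\xi^{[k]}\rangle\preceq1$.

For regular real $\xi$ and $\zeta$ we have $\langle\xi\rangle,\langle\xi^\circ\rangle\preceq1$, and so $\|W_\xi(x)\|_2\preceq1$. Orthogonality of the projections gives
$$\sum_{k\in\mathbb Z}(1+|k|)^\nu|E\xi_0\zeta_k|\preceq1,\qquad\sum_{k\in\mathbb Z}E\xi_0\zeta_k=E\xi_0^\circ\zeta_0^\circ.\tag{5}$$
The sequence $u$ is regular, with $u_t^{[k]}=c_k\varepsilon_t$, $u_t^\circ=C(1)\varepsilon_t$ and $\langle u\rangle=O(1)$.

For weights $(g_k)_{k\in\mathbb Z}$, define
$$Q_g(\xi,\zeta)=H^{-1}\sum_{s,t}g_{t-s}h_sh_t\xi_s\zeta_t .$$
Its mean is $\sum_kg_k\rho_kE\xi_0\zeta_k$, where $\rho_k=H^{-1}\sum_th_th_{t+k}$. Note that $0\le1-\rho_k\lesssim\min(1,\ell|k|/n)$.

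**Lemma 3.** Let $\xi$ and $\zeta$ be regular and real.

(a) If a function $g$ on $[0,\pi/\omega]$ satisfies $\int(1+x)|g|+\int|g|^2\preceq1$, then
$$\Big\|\int g\,W_\xi\overline{W_\zeta}-E(\xi_0^\circ\zeta_0^\circ)\int g\Big\|_2\lesssim n^{-c}.$$

(b) If $g\in\mathcal K$, then $\int g|W_u|^2$ has mean $\int g(x)F(\omega x)\,dx+O(\ell/m)$ and standard deviation $O(m^{-1/2})$.

(c) For $g=\kappa$ or $g=\tilde\kappa$, the standard deviation of $Q_g(\xi,\zeta)-Q_g(\xi^\circ,\zeta^\circ)$ is $O(n^{-c}m^{-1/2})$.

*Proof.* (a) The integral is the form $Q$ with weights $g_k=\int g(x)e^{-ik\omega x}dx$. These satisfy $\sum|g_k|^2=2\pi\omega^{-1}\int|g|^2$. By Lemma 2, the standard deviation is $O(\langle\xi\rangle\langle\zeta\rangle\|g\|m^{-1/2})$. For the mean, combine (5) with
$$|g_k\rho_k-g_0|\preceq\min(1,|k|\omega)\le(|k|\omega)^{\nu/2}.$$

(b) The standard deviation was bounded in (a). By symmetry we may use the weights $g_k=\int g(x)\cos(k\omega x)\,dx$. Then $\sum g_kEu_0u_k=\int g(x)F(\omega x)\,dx$. Also $|g_k|(1-\rho_k)\lesssim\ell/m$ and $\sum|Eu_0u_k|=O(1)$.

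(c) Both sequences satisfy $\sum g_k^2\lesssim1/\omega$ and $\sum(g_{k+1}-g_k)^2\preceq\omega$. For $\kappa$, the second bound follows from Parseval's identity and the bounded support of $K$.

Hence the array $a_{st}=g_{t-s}h_sh_t/H$ has norm $O(m^{-1/2})$. Shifting either index by one changes it by an array of norm $\preceq\omega m^{-1/2}$. The difference in (c) equals
$$\sum_{j,k\ge0}\ \sum_{s,t}(a_{s+j,t+k}-a_{st})\,\xi_s^{[j]}\zeta_t^{[k]}.$$
By Lemma 2, its standard deviation is
$$\preceq m^{-1/2}\sum_{j,k}\langle\xi^{[j]}\rangle\langle\zeta^{[k]}\rangle\min(1,(j+k)\omega)\preceq m^{-1/2}\omega^{\nu/2}.\qquad∎$$

### 4.3 The control variates

For $A\in\mathcal A$, define
$$B(z)=A(z)(1-z)^{D-d}C(z),\qquad S_t=\sum_kB_k\varepsilon_{t-k},\qquad\chi_t=e^{iS_t}-\Pi .$$
Here $\Pi=\prod_k\varphi(B_k)$, and $\varphi$ is the characteristic function of $\varepsilon_0$.

We have $|(1-z)^b|_\nu\le e^{O(b)}$ for $b\ge3$, and $D\to\infty$. So for large $n$,
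$$|B|_\nu\preceq1,\qquad |B/(1-z)^4|_0\preceq1,\qquad B(1)=0.\tag{6}$$
Direct calculation gives
$$\chi_0^{[k]}=\prod_{j<k}\varphi(B_j)\cdot\big(e^{iB_k\varepsilon_0}-\varphi(B_k)\big)\cdot\exp\Big(i\sum_{j\ge1}B_{k+j}\varepsilon_{-j}\Big).\tag{7}$$
Thus $\delta_0(\chi^{[k]})\lesssim|B_k|$, and $\delta_j(\chi^{[k]})\lesssim|B_k||B_{k+j}|$ for $j\ge1$. It follows that $\chi$ is regular and that
$$\sum_{j\ge q}\delta_j(\chi^\circ)\preceq q^{-\nu}\qquad(q\ge1).\tag{8}$$

Let $\eta_t$ be the vector of real and imaginary parts of the $\chi_t$, for $A\in\mathcal A$. We claim that
$$\|W_Z(x)-W_\eta(x)\|_2\ \text{ is negligible, uniformly on }\mathcal X.\tag{9}$$
Fix an integer $k>M$ and let $t\ge n/(2\ell)$. Then $\Delta^kX_t$ differs from the untruncated filter $(1-z)^{k-d}$ applied to $u$ by $O(t^{M-k})$ in $L^2$. The remaining filter $A(z)(1-z)^{D-k}$ has length $O(N)$ and $|\cdot|_0$-norm $\preceq1$.

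Since $k$ is arbitrary, $\sum_jA_j\Delta^DX_{t-j}-S_t$ is negligible in $L^2$ wherever $h_t\ne0$. Sine and cosine are Lipschitz, and the transform of a constant is negligible by Lemma 1. This proves (9).

The next lemma shows that the correction adds no first-order bias.

**Lemma 4.** $|EQ_{\tilde\kappa}(u,\eta)|\preceq\omega^{2\nu}$. In particular, it is $O(n^{-c}m^{-1/2})$.

*Proof.* We have $E\varepsilon_0e^{ib\varepsilon_0}=ib\varphi(b)+O(b^2)$ uniformly in $b\in\mathbb R$. Hence $E\varepsilon_{-l}\chi_0=i\Pi B_l+O(B_l^2)$, and
$$EQ_{\tilde\kappa}(u,\chi)=i\Pi\sum_jc_j\sum_k\tilde\kappa_k\rho_kB_{k+j}+O\Big(\sum_{l\ge1/(\ell\omega)}B_l^2\Big).$$
The remainder is $\preceq\omega^{2\nu}$ by (6). The fourth differences of $\tilde\kappa_k\rho_k$ are $\preceq\omega^4$. So four summations by parts and (6) show that the first term is $\preceq\omega^4$. Finally, $\beta<2\nu<4$. ∎

Let $\gamma$ minimize $E(u_0^\circ-\gamma^\top\eta_0^\circ)^2+\|\gamma\|^2/\ell$, and write the minimum as $F(0)v_n$. Comparison with $\gamma=0$ gives $\|\gamma\|^2\le\ell F(0)$. Put
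$$\zeta_t=\varepsilon_t-\gamma^\top\eta_t^\circ/C(1),\qquad \zeta_t^*=\psi(\varepsilon_t)/\mathcal I,$$
with $\zeta_t^*=0$ if $\mathcal I=\infty$. Note that $E\zeta_0^2\le v_n$.

The next lemma shows that the control variates recover the efficient score.

**Lemma 5.** $v_n\to1/\mathcal I$ and $\|\zeta_0-\zeta_0^*\|_2\to0$.

*Proof. Step 1: a formula for $\chi^\circ$.* Suppose that $b^2:=\sum_{k\ge1}B_k^2\le1$. In $L^2$, the last factor of (7) is $1+O(b)$, and it is independent of $\varepsilon_0$. For $k\ge1$, the first factor is $\varphi(B_0)+O(b^2)$ and the second is $iB_k\varepsilon_0+O(B_k^2)$. Since $\sum_{k\ge1}B_k=-B_0$, summing over $k$ gives
$$\chi_0^\circ=e^{iB_0\varepsilon_0}-\varphi(B_0)-iB_0\varphi(B_0)\varepsilon_0+O_{L^2}\big(b(1+|B|_0)\big).\tag{10}$$

*Step 2: choice of filter.* Fix $\tau\in\mathbb R$. Let $q=2^{10D}$ and
$$R(z)=1-\frac1q\sum_{k=1}^qz^k=(1-z)R_1(z),\qquad |R_1|_\nu\le q^3 .$$
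The polynomial $B^*=\tau R^{2D}$ has constant term $\tau$, and $|B^*|_0\le|\tau|4^D$. The coefficients of every positive power of $1-R$ have Euclidean norm at most $q^{-1/2}$. So the nonconstant coefficients of $B^*$ have Euclidean norm at most $|\tau|4^Dq^{-1/2}=|\tau|8^{-D}$.

We can write $B^*=A^*(1-z)^{D-d}C$, where
$$A^*=\tau(1-z)^{D+d}R_1^{2D}/C,\qquad |A^*|_\nu\le e^{O(D^2)}=N^{o(1)}.$$
Truncate $A^*$ at degree $N$ and round its coefficients. For large $n$ this gives $A\in\mathcal A$ with $|A-A^*|_0\le N^{o(1)-\nu}+2/N$. Hence $|B-B^*|_0\le N^{-c}$.

For this $A$ we have $B_0\to\tau$ and $b(1+|B|_0)\lesssim(8^{-D}+N^{-c})4^D\to0$.

*Step 3: upper bound on $v_n$.* Let $g$ be a finite real combination of the functions $\cos\tau x$ and $\sin\tau x$, with $Eg'(\varepsilon_0)=1$. By (10) and Step 2, there are vectors $\gamma'$ of bounded norm such that
$$\gamma'^\top\eta_0^\circ\to g(\varepsilon_0)-Eg(\varepsilon_0)-\varepsilon_0\quad\text{in }L^2 .$$
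Using $-C(1)\gamma'$ in the minimization gives $\limsup v_n\le Eg(\varepsilon_0)^2$.

By Huber (1981, Section 4.4),
$$\mathcal I=\sup_{g\in C_c^1}\frac{\{Eg'(\varepsilon_0)\}^2}{Eg(\varepsilon_0)^2},$$
including when $\mathcal I=\infty$. Each $g\in C_c^1$ is, together with its derivative, a bounded pointwise limit of trigonometric polynomials: periodize with a growing period and take Fejér means. Therefore $\limsup v_n\le1/\mathcal I$. This proves the lemma when $\mathcal I=\infty$.

*Step 4: identification of the limit.* Let $\mathcal I<\infty$. Integration by parts gives
$$E\psi(\varepsilon_0)=0,\qquad E\varepsilon_0\psi(\varepsilon_0)=1,\qquad E\psi(\varepsilon_0)e^{ib\varepsilon_0}=ib\varphi(b).$$
By (7), $E\psi(\varepsilon_0)\chi_0^\circ=i\Pi B(1)=0$. So $E\psi(\varepsilon_0)\zeta_0=1$, and
$$0\le E(\zeta_0-\zeta_0^*)^2=E\zeta_0^2-1/\mathcal I\le v_n-1/\mathcal I .$$
Together with Step 3, this proves both claims. ∎

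### 4.4 A central limit theorem

**Lemma 6.** Suppose that $|g_k|\lesssim\omega m^{-1/2}(1+k\omega)^{-1}$ and $n\sum_{k\ge1}g_k^2\to\sigma^2$. Put $y_t=\sum_{k=1}^{t-1}g_k\varepsilon_{t-k}$ for $t\le n$. Then
$$\sum_{k<n}|g_k|\to0,\qquad\sum_ty_t^2\to_p\sigma^2,\qquad\max_t|y_t|\to_p0 .$$
If $\mathcal I<\infty$, then also $\sum_ty_t\psi(\varepsilon_t)\Rightarrow\mathcal N(0,\sigma^2\mathcal I)$.

*Proof.* The bound on $g_k$ gives $\sum_{k<n}|g_k|\lesssim\ell/\sqrt m$ and $\sum\min(k,n)g_k^2\lesssim\ell/m$. Hence $E\sum y_t^2\to\sigma^2$.

Write $y=\mathbf G\varepsilon$, with $\mathbf G$ a Toeplitz matrix. Then
$$\mathrm{Var}\sum_t y_t^2\lesssim\|\mathbf G^\top\mathbf G\|^2\le\|\mathbf G\|_{op}^2\|\mathbf G\|^2\to0 .$$
Also $\sum Ey_t^4\lesssim n(\sum g_k^2)^2\to0$, so $\max|y_t|\to_p0$. This gives the conditional Lindeberg condition, and the martingale central limit theorem applies (Hall and Heyde 1980, Corollary 3.1). ∎

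## 5. Proof of Theorem 1

In both parameter classes, $F(\omega x)/F(0)=1+O(m^{-1/2})$ on $[0,1]\cup\operatorname{supp}K$. In particular, $b_n=O(m^{-1/2})$. Call a remainder *small* if it is $O_p(n^{-c}m^{-1/2})$.

**Step 1: the pilot.** Put $V_0(x)=(1-e^{i\omega x})^dW_X(x)$. Lemma 1 gives $\|V_0(x)-W_u(x)\|_2\preceq1/(mx)$ on $\mathcal X$.

On $[1/4,1]$ we have $|W_X|^2=(\omega x)^{-2d}(1+O(\omega^2))|V_0|^2$. By Lemma 3(b), for $a=1/4$ and $a=1/2$,
$$\omega^{2d}\int_a^{2a}|W_X|^2=F(0)\int_a^{2a}x^{-2d}dx+O_p(m^{-1/2}).$$
The ratio of the two leading terms is $2^{1-2d}$. Hence $\theta:=\tilde d-d=O_p(m^{-1/2})$.

**Step 2: linearization.** Let $\Lambda(x)=\log(1-e^{i\omega x})$, which is $O(\ell)$ on $\mathcal X$. Since $V=e^{\theta\Lambda}V_0$,
$$|V-(1+\theta\Lambda)W_u|\le O_p(1)\big(|V_0-W_u|+\ell^2m^{-1}|W_u|\big).$$
The factor $O_p(1)$ does not depend on $x$. The bracket has $L^2$ norm $\preceq(1+1/x)/m$.

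By (9) and Lemma 3(a), the statistics $\hat G$, $\hat\Sigma$ and $\hat\Omega$ are therefore within $O_p(n^{-c})$ of $F(0)$, $Eu_0^\circ\eta_0^\circ$ and $E\eta_0^\circ\eta_0^{\circ\top}$. The regularized inverses have operator norm at most $\ell$. Thus
$$|\hat G-F(0)|+\|\hat\gamma-\gamma\|+|\hat v-v_n|=O_p(n^{-c}).\tag{11}$$
With Lemma 5, this proves $\hat v\to_p1/\mathcal I$.

Now consider the integrals defining $\hat d$. Replace $V$ by $(1+\theta\Lambda)W_u$, replace $W_Z$ by $W_\eta$, and drop the $\theta^2$ term. On $\mathcal X$ we have $|K|+|\tilde K|\preceq(1+x)^{-3}$, so the error is $O_p(n^{o(1)}/m)$. Extending the resulting integrals down to $0$ costs $O_p(n^{o(1)}m^{-3/4})$. Both errors are small.

Apply Lemma 3(a) to the terms linear in $\theta$. The constants that arise are
$$2\int K\,\mathrm{Re}\,\Lambda=-1+O(\omega^2),\qquad \mathrm{Re}\int_0^{\pi/\omega}\tilde K\Lambda=\frac12\int_{-\pi/\omega}^{\pi/\omega}\tilde K\Lambda=0 .$$
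The first identity follows from the two constraints on a kernel. The second holds because $\tilde K$ and $\Lambda$ contain only positive powers of $e^{i\omega x}$. So, up to small remainders,
$$\int_{\mathcal X}K|V|^2=Q_\kappa(u,u)-\theta F(0),\qquad \mathrm{Re}\int_{\mathcal X}\tilde KV\overline{W_Z}=2Q_{\tilde\kappa}(u,\eta).$$

**Step 3: martingale form.** The forms $Q_\kappa(u^\circ,u^\circ)$ and $Q_{\tilde\kappa}(u^\circ,\eta^\circ)$ have mean zero, because $\kappa_0=\tilde\kappa_0=0$. By Lemma 2 they are $\preceq m^{-1/2}$ in $L^2$.

Lemmas 3(b), 3(c) and 4 give, up to small remainders,
$$Q_\kappa(u,u)=F(0)b_n+Q_\kappa(u^\circ,u^\circ),\qquad Q_{\tilde\kappa}(u,\eta)=Q_{\tilde\kappa}(u^\circ,\eta^\circ).$$
Substitute these and (11) into the definition of $\hat d$. The pilot error $\theta$ cancels, and
$$\hat d-d-b_n=\frac2H\sum_{s<t}h_sh_t\varepsilon_s\big\{(\kappa_{t-s}-\tilde\kappa_{t-s})\varepsilon_t+\tilde\kappa_{t-s}\zeta_t\big\}+o_p(m^{-1/2}).$$
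By (1), the part containing $\kappa-\tilde\kappa$ has variance $O(1/(m\ell))$.

**Step 4: the efficient score.** Let $Y_t=\sum_s\tilde\kappa_{t-s}h_s\varepsilon_s$ and $q=\lceil1/(\ell\omega)\rceil$. Then $Y_t$ is $\mathcal F_{t-q}$-measurable, and $\|Y_t\|_4\lesssim\omega^{-1/2}$.

The variable $E(\zeta_t-\zeta_t^*\mid\varepsilon_{t-q+1},\dots,\varepsilon_t)$ is independent of $Y_t$. It tends to $0$ in $L^2$ by Lemma 5. Its $L^4$ distance from $\zeta_t-\zeta_t^*$ is at most $\sum_{j\ge q}\delta_j(\zeta)$, which tends to $0$ by (8).

Hence $\|(\zeta_t-\zeta_t^*)Y_t\|_2=o(\omega^{-1/2})$ uniformly in $t$. These products are martingale differences, so replacing $\zeta_t$ by $\zeta_t^*$ costs $o_p(m^{-1/2})$.

The variables $\varepsilon_s\zeta_t^*$, for $s<t$, are orthogonal. Also $h_t=1$ for all but $O(n/\ell)$ indices $t\le n$. By (1) we may therefore replace $\tilde\kappa$ by $\kappa$, and $h_sh_t/H$ by $1/n$. This gives
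$$\hat d-d-b_n=\frac2n\sum_{1\le s<t\le n}\kappa((t-s)\omega)\,\varepsilon_s\zeta_t^*+o_p(m^{-1/2}).\tag{12}$$

If $\mathcal I=\infty$, the sum vanishes. Otherwise apply Lemma 6 with $g_k=2\sqrt m\,\kappa_k/n$, for which $n\sum g_k^2=\|K\|^2$ by (1). The parameter sequence was arbitrary, so the convergence is uniform. ∎

## 6. Lower bounds

### 6.1 Least favorable submodels

**Proposition 7.** Let $\mathcal I<\infty$, $m\asymp n^{2\beta/(2\beta+1)}$ and $|d_0|<M$. Let $\Gamma$ be smooth on $[0,\infty)$, constant near $0$, and equal to $2\log x$ for large $x$. Put
$$p(x)=\Gamma(x)-2\log x,\qquad x_\lambda=2|\sin(\lambda/2)|/\omega .$$
For each $\vartheta\in\mathbb R$, with $\delta=\vartheta/\sqrt m$, there is a filter $C_\delta$ with the following properties.

(i) For large $n$, $(d_0+\delta,C_\delta,0)\in\Theta$, and
$$\log\{F(\lambda)/F(0)\}=\delta\{\Gamma(x_\lambda)-\Gamma(0)\}.$$

(ii) Suppose that one observes $(\varepsilon_t)_{t\le0}$ as well as $X_1,\dots,X_n$. Then these models are locally asymptotically normal (LAN) in $\vartheta$, with information $\mathcal I\|p\|^2$. That is, under $\vartheta=0$,
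$$\log\frac{dP_\vartheta}{dP_0}=\vartheta\,\Xi_n-\tfrac12\vartheta^2\mathcal I\|p\|^2+o_p(1),\qquad \Xi_n\Rightarrow\mathcal N(0,\mathcal I\|p\|^2).$$

Revealing the past innovations can only help the statistician. So lower bounds in this experiment apply to the original one.

*Proof.* (i) Let $p_k=\pi^{-1}\int_0^\pi p(x_\lambda)\cos(k\lambda)\,d\lambda$, which is $O(\omega)$. Since $2\log|1-e^{i\lambda}|=-2\sum k^{-1}\cos k\lambda$, the corresponding coefficients of $\Gamma(x_\lambda)$ are $\Gamma_k=p_k-1/k$ for $k\ge1$.

The function $\Gamma(x_\lambda)$ is smooth and periodic. Its fourth derivative is $O((\omega+|\lambda|)^{-4})$ on $[-\pi,\pi]$, so $|\Gamma_k|\lesssim k^{-4}\omega^{-3}$. Combining the two bounds,
$$|\Gamma_k|\lesssim k^{-1}(1+k\omega)^{-3},\qquad |p_k|\lesssim\omega(1+k\omega)^{-1}.$$
Define
$$\mathcal H(z)=\sum_{k\ge1}p_kz^k,\qquad \mathcal G(z)=\sum_{k\ge1}\Gamma_kz^k=\mathcal H(z)+\log(1-z),\qquad C_\delta=e^{\delta\mathcal G}.$$
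Then $|\delta\mathcal G|_\nu\lesssim m^{-1/2}\omega^{-\nu}\asymp\omega^{\beta-\nu}\to0$. Hence $|C_\delta^{\pm1}|_\nu\to1<M$. Also $2\,\mathrm{Re}\,\mathcal G(e^{i\lambda})$ equals $\Gamma(x_\lambda)$ up to an additive constant. This proves (i).

(ii) Parseval's identity gives $(n/m)\sum_{k\ge1}p_k^2\to\|p\|^2$. So Lemma 6 applies to
$$y_t=m^{-1/2}\sum_{k=1}^{t-1}p_k\varepsilon_{t-k},$$
with $\sigma^2=\|p\|^2$. Put $\Xi_n=\sum y_t\psi(\varepsilon_t)$.

For a power series $A$, let $A_+$ be its $n\times n$ lower triangular Toeplitz matrix. Let $\iota_t=\sum_{k\ge t}(C_\delta)_k\varepsilon_{t-k}$ be the contribution of the past to $u_t$ under $\vartheta$.

Under $\vartheta=0$, the innovation vector is $\varepsilon=\Delta_+^{d_0}X$. The innovations computed from the same data under $\vartheta$ are
$$(e^{-\delta\mathcal H})_+\varepsilon-(1/C_\delta)_+\iota=:\varepsilon-y'.$$
Here $y'_t$ is $\mathcal F_{t-1}$-measurable, and the Jacobian is $1$. So the likelihood ratio is $\prod_tf(\varepsilon_t-y_t')/f(\varepsilon_t)$.

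We next show that $E\|y'-\vartheta y\|^2\to0$. By Lemma 6, $\|\delta\mathcal H_+\|_{op}\to0$ and $\|\delta\mathcal H_+\|=O(1)$. Therefore
$$\|e^{-\delta\mathcal H_+}-I+\delta\mathcal H_+\|\lesssim\|\delta\mathcal H_+\|_{op}\,\|\delta\mathcal H_+\|\to0 .$$
For the contribution of the past, the area formula gives
$$E\|\iota\|^2\le\sum_kk(C_\delta)_k^2=\frac1\pi\iint_{|z|<1}|C_\delta'|^2\le|C_\delta|_0^2\,\delta^2\sum_kk\Gamma_k^2\lesssim\frac{\ell}{m}.$$
This proves the claim. It follows that $\sum y_t'^2\to_p\vartheta^2\sigma^2$, $\max|y_t'|\to_p0$ and $\sum y_t'\psi(\varepsilon_t)=\vartheta\Xi_n+o_p(1)$.

Finally, put $U_t=\{f(\varepsilon_t-y_t')/f(\varepsilon_t)\}^{1/2}-1$. Since $\mathcal I<\infty$, the function $\sqrt f$ is differentiable in $L^2$ under translation. Thus
$$E\big[(U_t-\tfrac12y_t'\psi(\varepsilon_t))^2\mid\mathcal F_{t-1}\big]=o(y_t'^2),\qquad E[U_t\mid\mathcal F_{t-1}]=-\tfrac18\mathcal Iy_t'^2+o(y_t'^2).$$
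By Lenglart's inequality and the conditional Lindeberg condition,
$$\sum U_t=\tfrac12\vartheta\Xi_n-\tfrac18\mathcal I\vartheta^2\sigma^2+o_p(1),\qquad\sum U_t^2\to_p\tfrac14\mathcal I\vartheta^2\sigma^2,\qquad\max|U_t|\to_p0 .$$
Expanding $2\sum\log(1+U_t)$ gives (ii). ∎

### 6.2 Proof of Theorem 2

The upper bound is Theorem 1 with $K=K_{LW}$, since $b_n=0$ on $\Theta_m^\flat$.

For the lower bound, fix $\epsilon\in(0,1)$. Take a smooth $\Gamma$ with $\Gamma=-2$ on $[0,1]$, $\Gamma=2\log x$ on $[1+\epsilon,\infty)$, and $|\Gamma|\le2$ in between. Since $x_\lambda\le\lambda/\omega$, the submodel of Proposition 7 lies in $\Theta^\flat_m$ for each fixed $\vartheta$ and large $n$. Moreover,
$$\|p\|^2=4\int_0^1(1+\log x)^2dx+O(\epsilon)=4+O(\epsilon).$$

We use the local asymptotic minimax theorem (van der Vaart and Wellner 1996, Theorem 3.11.5). It states that under LAN with information $J$, any estimators $S_n$ satisfy
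$$\sup_{\mathcal T\subset\mathbb R\text{ finite}}\ \liminf_n\ \max_{\vartheta\in\mathcal T}E_\vartheta\,\mathcal L(|S_n-\vartheta|)\ge E\,\mathcal L(|\mathcal N(0,1/J)|).$$
Apply it to $S_n=\sqrt m(T_n-d_0)$ with $J=\mathcal I\|p\|^2$, and let $\epsilon\to0$. ∎

### 6.3 Proof of Theorem 3

We match a linear estimator with a hardest pair of hypotheses. This follows the approach developed for regression by Sacks and Ylvisaker (1978), Donoho (1994) and Armstrong and Kolesár (2018).

**The optimal kernel.** Write $J=J_\beta$. The integral defining $J$ is finite, positive, convex and continuously differentiable in $b$. It tends to infinity with $|b|$. Let $b_*$ be a minimizer, and put
$$p_*(x)=\operatorname{sgn}(b_*-2\log x)\,\big(|b_*-2\log x|-x^\beta\big)_+,\qquad J'=\int|p_*(x)|x^\beta dx .$$
Then $p_*\in\mathcal K$ and $\|p_*\|^2=J$. The first-order condition for $b_*$ is $\int p_*=0$. Consequently,
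$$-2\int p_*\log x=\int p_*\,(b_*-2\log x)=J+J'.$$
So $K_*=p_*/(J+J')$ is a kernel.

Define $\omega_*$ by $L\omega_*^\beta=r_n$, and put $m_*=n\omega_*/(2\pi)$. Then $m_*\asymp n^{2\beta/(2\beta+1)}$ and
$$\sqrt{m_*}\;r_n=z_\alpha/\sqrt{\mathcal IJ}.\tag{13}$$

**Upper bound.** Use $K_*$ and $m_*$ in Theorem 1. On $\Theta(L)$,
$$|b_n|\le\frac{J'}{J+J'}\,r_n,\qquad \frac{z_\alpha\|K_*\|}{\sqrt{m_*\mathcal I}}=\frac{J}{J+J'}\,r_n .$$
The two right-hand sides sum to $r_n$. So each one-sided error probability at radius $r_n$ has uniform limit superior at most $\alpha$. At radius $(1+\epsilon)r_n$ it is strictly below $\alpha$. Hence $\limsup r_n^*/r_n\le1$.

**Lower bound.** The function $\Gamma_*=p_*+2\log x$ satisfies $|\Gamma_*(x)-b_*|\le x^\beta$, and it equals $2\log x$ for large $x$.

Fix $\epsilon\in(0,1/2)$. Replace $\Gamma_*$ by $b_*$ on a short initial interval, and then mollify on a compact subset of $(0,\infty)$. This gives a $\Gamma$ as in Proposition 7 with
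$$|\Gamma(x)-\Gamma(0)|\le(1+\epsilon)x^\beta,\qquad\|p\|\le(1+\epsilon)\sqrt J .$$

Take $m=m_*$ and $\delta=\pm(1-2\epsilon)r_n$. By (13), the corresponding values of $\vartheta$ do not depend on $n$. We have $\sup_\lambda|\delta\{\Gamma(x_\lambda)-\Gamma(0)\}|\lesssim\ell/\sqrt m\to0$. So for large $n$,
$$|F(\lambda)/F(0)-1|\le(1+o(1))(1-2\epsilon)(1+\epsilon)L\lambda^\beta\le L\lambda^\beta .$$
Both hypotheses therefore lie in $\Theta(L)$.

By LAN and the Neyman–Pearson lemma, the least sum of error probabilities for testing between them tends to $2\Pr(\mathcal N(0,1)>a)$, where
$$a=|\vartheta|\sqrt{\mathcal I}\,\|p\|\le(1-2\epsilon)(1+\epsilon)z_\alpha<z_\alpha .$$
This limit exceeds $2\alpha$. But if $r_n^*<(1-2\epsilon)r_n$, then for some estimator $T_n$ the sign of $T_n-d_0$ is a test with error sum at most $2\alpha$. Hence $\liminf r_n^*/r_n\ge1-2\epsilon$.

**Unknown $\mathcal I$.** Compute $\hat v$ with bandwidth $n^{2\beta/(2\beta+1)}$, and round it to $\check v=\max(1,\lceil\ell\hat v\rceil)/\ell$. Define $\hat r$ and $\hat m$ by substituting $\check v$ for $1/\mathcal I$ in $r_n$ and $m_*$. Let $\hat d^*$ be the estimator with kernel $K_*$ and bandwidth $\hat m$.

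Consider any parameter sequence. By (11) and Lemma 5, $\hat r/r_n\to_p1$. Also $\ell(\hat v-v_n)\to_p0$. So, with probability tending to one, $\hat m$ takes one of two deterministic values. Each has the form $a_nm_*$ with $a_n\to1$.

Expansion (12) holds at both values, and the bias bound changes by a factor $1+o(1)$. By Parseval's identity, the leading term of (12) differs from the one at $m_*$ by a centered variable of variance
$$O\big(m_*^{-1}\|a_n^{-1}K_*(\cdot/a_n)-K_*\|^2\big)=o(1/m_*).$$
The upper-bound calculation therefore applies to $\hat d^*$ and $\hat r$. ∎

## 7. Proof of Theorem 4

This section uses the assumptions of Shimotsu and Phillips (2005) in place of ours. They imply the following:

* $X=\Delta_+^{-d}u$, with $u_t=\sum c_k\varepsilon_{t-k}$ and $\sum c_k^2<\infty$.
* The $\varepsilon_t$ are martingale differences with conditional variance $1$ and uniformly integrable squares.
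* $F(\lambda)\to F(0)\in(0,\infty)$ as $\lambda\to0$.
* The integer $m$ satisfies $1/m+m/n\to0$.

Put $\lambda_j=2\pi j/n$ and
$$w_j(\theta)=n^{-1/2}\sum_{t=1}^n(\Delta_+^\theta u_t)e^{it\lambda_j},\qquad G_n(\theta)=\frac1m\sum_{j=1}^m|w_j(\theta)|^2 .$$
Take $M\ge\Delta_2-\Delta_1$. Since $m^{-1}\sum_{j\le m}\log\lambda_j=\log(\omega/e)+o(1)$, the ELW objective $R$ satisfies
$$R(d+\theta)-R(d)=\log\frac{G_n(\theta)}{G_n(0)}-2\theta\log(\omega/e)+o(1)\tag{14}$$
uniformly in $|\theta|\le M$. They show in their Section 4.1 that $G_n(0)\to_pF(0)$.

The idea is to bound the untapered objective from below by a tapered one.

**Step 1: comparison.** Let $h(v)=(1-\cos^{2p}\pi v)^q$, with integers $p\ge1$ and $q\ge M+3$. This is a trigonometric polynomial of period $1$ with $0\le h\le1$. For fixed $q$, we have $\int_0^1h^2\to1$ as $p\to\infty$.

Let $w_j^h(\theta)$ be $w_j(\theta)$ with the factor $h(t/n)$ inserted in the sum. Then $w^h$ is the convolution of $w$ with the finitely many Fourier coefficients of $h$. This convolution is a contraction for the Euclidean norm, because $|h|\le1$.

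Let $\mathcal J$ be the set of integers in $[\epsilon m,(1-\epsilon)m]$. For large $m$ and $j\in\mathcal J$, $w_j^h$ involves only $w_1,\dots,w_m$. Hence, for every $\theta$,
$$G_n(\theta)\ge\frac1m\sum_{j\in\mathcal J}|w_j^h(\theta)|^2 .\tag{15}$$

**Step 2: removing the filter.** Formulas (2) and (3) remain valid for this taper, with $n$ in place of $H$. Extended by zero outside $[0,1]$, $h$ is $C^{2q-1}$. So $|\hat g(y)|\lesssim n(1+n|y|)^{1-2q}$.

The function $F$ is integrable, and bounded near $0$. So $\|\mathcal U(re^{iy})\|_2$ is $O(\sqrt n)$ for $y$ near $0$, and $O(n)$ everywhere. In particular, $\|\mathcal U(re^{i(\lambda_j-y)})\|_2\lesssim\sqrt n(1+n|y|)$. Therefore, uniformly in $j\in\mathcal J$,
$$\Big\|\sup_{|\theta|\le M}\big|(1-e^{i\lambda_j})^{-\theta}w_j^h(\theta)-w_j^h(0)\big|\Big\|_2=O(1/m).\tag{16}$$

**Step 3: a law of large numbers.** For fixed $\theta$, write
$$T(\theta):=\frac1m\sum_{j\in\mathcal J}(j/m)^{2\theta}|w_j^h(0)|^2=\sum_{s,t}a_{st}\varepsilon_s\varepsilon_t,$$
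with $(a_{st})$ real, symmetric and nonnegative definite. By continuity of $F$ at $0$, $E|w_j^h(0)|^2\to F(0)\int h^2$ uniformly in $j\in\mathcal J$. So the trace $ET(\theta)$ tends to
$$\bar T(\theta)=F(0)\int_0^1h^2\cdot\int_\epsilon^{1-\epsilon}x^{2\theta}dx .$$

For any unit vector $b$, we have $E|\sum_jb_jw_j^h(0)|^2=O(1)$. Indeed, frequencies near $0$ contribute $O(1)$ by Parseval's identity, and the others contribute $O(m/n)$. Hence $(a_{st})$ has operator norm $O(1/m)$, and $\sum a_{st}^2=O(1/m)$.

The off-diagonal part of $T(\theta)$ thus has variance $O(1/m)$. The diagonal part satisfies $\sum a_{tt}(\varepsilon_t^2-1)\to_p0$, by truncation and uniform integrability. So $T(\theta)\to_p\bar T(\theta)$ for each real $\theta$. Since $T$ is convex, the convergence is uniform on $[-M,M]$.

**Step 4: conclusion.** Combine (14)–(16) with Step 3. Uniformly in $|\theta|\le M$,
$$R(d+\theta)-R(d)\ge\log\Big\{\int_0^1h^2\cdot\int_\epsilon^{1-\epsilon}(ex)^{2\theta}dx\Big\}+o_p(1).$$
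Since $\int_0^1\log(ex)\,dx=0$, Jensen's inequality gives $\int_0^1(ex)^{2\theta}dx\in(1,\infty]$ for $\theta\ne0$.

Fix $\delta>0$. By compactness, some $\epsilon>0$ makes the minimum of $\int_\epsilon^{1-\epsilon}(ex)^{2\theta}dx$ over $\delta\le|\theta|\le M$ greater than $1$. Now choose $p$ so large that this remains true after multiplying by $\int h^2$. With probability tending to one, $R$ then has no minimizer with $|\theta|\ge\delta$. This proves consistency.

With probability tending to one, the estimator is therefore also a minimizer over $[\Delta_1,\Delta_2]\cap[d-1,d+1]$. Theorem 2.2 of Shimotsu and Phillips (2005) applies to that interval, and gives the $\mathcal N(0,1/4)$ limit. ∎
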